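# $L^1$ estimates for Riesz potentials: inexact constraints and the sharp dimension threshold

Claude

*Autonomous unpublished manuscript*

## 1. Known results and new results

Throughout, $F$ is a finite $\mathbb C^\ell$-valued measure on $\mathbb R^N$ with total variation $\|F\|$. We take $0<\alpha<N$ and $q=N/(N-\alpha)$. We write $P_k$ for the Littlewood–Paley projections, $\mathcal R$ for the vector Riesz transform, and $M$ for the maximal operator.

Let $T=m(D)$, where the matrix symbol $m$ is smooth on $\mathbb R^N\setminus\{0\}$ and positively homogeneous of degree $0$. Call $T$ *cocanceling* if $\bigcap_{\xi\ne0}\ker m(\xi)=\{0\}$. A homogeneous differential operator $L$ corresponds to $m(\xi)=L(\xi/|\xi|)$.

### Known results

Schikorra, Spector and Van Schaftingen [SSV] proved that $\|I_\alpha u\|_{L^q}\lesssim\|\mathcal Ru\|_{L^1}$ for $N\ge2$. Stronger results are known in three directions.

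**Finer norms under an exact constraint.** Spector [Sp] replaced $L^q$ by $L^{q,1}$. Hernandez and Spector [HS] did the same for divergence-free fields. Stolyarov [St1] proved
$$\sum_k2^{-k\alpha}\|P_kF\|_{L^{q,1}}\lesssim\|F\|$$
on every closed translation and dilation invariant space without Dirac masses. An anisotropic version is in [St2].

**Inexact constraints.** Bourgain and Brezis [BB] found estimates of the form $\|F\|_{X'}\lesssim\|F\|+\|TF\|_{X'}$ for $X=\dot W^{1,N}$. These extend to all cocanceling differential operators [VS]. For Hodge systems, such an estimate says that every $l$-form in $X$ has the same exterior derivative as a bounded form in $X$. This is known for:

- $\dot F^{N/p}_{p,s}$ with $1<p,s<\infty$ and $p>N-l$ (Bousquet, Russ, Wang and Yung [BRWY]);
- $\dot B^{N/p}_{p,s}$ with $1\le s\le p\le2$, and $\dot F^{N/p}_{p,s}$ with $1<p\le s\le2$ (Arsénio [A1, A2]);
- $\dot F^{N/p}_{p,2}$ with $1<p<\infty$ (Dai, Deng, Shi, Wu and Yang [D]).

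Curcă [C] obtained some further spaces by real interpolation.

**Atoms and traces.** Following Spector and Stolyarov [SS], a *$\beta$-atom* is a measure $A$ of mean zero, supported in a cube of side $r$, with
$$\|A\|\le1,\qquad \sup_{\tau>0}\tau^{(N-\beta)/2}\|e^{\tau\Delta}A\|_\infty\le r^{-\beta}.$$
They proved that $\ell^1$-sums of $\beta$-atoms, $\beta>0$, satisfy Stolyarov's estimate and charge no set of Hausdorff dimension less than $\beta$. Atomic decompositions and $L^1$ trace inequalities are known for particular constraints, notably gradients and divergence-free fields [HS, RSS, SSS]. The general trace problem is described as open in [SS].

### New results

**Theorem 1.** *Let $T$ be cocanceling and $1\le r,s\le\infty$. Every finite measure $F$ satisfies*
$$\Big\|\sum_k2^{-k\alpha}|P_kF|\Big\|_{L^{q,r}}\lesssim\|F\|+\Big\|\sup_k2^{-k\alpha}|P_kTF|\Big\|_{L^{q,r}},\tag{1}$$
$$\big\|\big(2^{-k\alpha}\|P_kF\|_{L^{q,r}}\big)_k\big\|_{\ell^s}\lesssim\|F\|+\big\|\big(2^{-k\alpha}\|P_kTF\|_{L^{q,r}}\big)_k\big\|_{\ell^s},\tag{2}$$
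$$\|I_\alpha F\|_{L^{q,r}}\lesssim\|F\|+\|TI_\alpha F\|_{L^{q,r}}.\tag{3}$$
*Estimate (2) also holds for $\alpha=N$, with $L^\infty$ in place of $L^{q,r}$.*

Dirac masses show that cocancellation is necessary. For $N\ge2$, taking $m(\xi)v=\xi\wedge v/|\xi|$ in (3) gives
$$\|I_\alpha u\|_{L^{q,r}}\lesssim\inf\big\{\|F\|+\|I_\alpha H\|_{L^{q,r}}:\ \mathcal Ru=F+H\big\}.$$
The theorems of [SSV] and [Sp] are the cases $H=0$ with $r=q$ and $r=1$. The case $r=q$ with general $H$ follows from [BRWY]. To my knowledge, the endpoint $r=1$ is new even in this example.

**Corollary 2.** *Let $T$ be cocanceling and $1\le s\le\infty$. Let $X=\dot B^{N/p}_{p,s}$ with $1\le p<\infty$, or $X=\dot F^{N/p}_{p,s}$ with $1<p<\infty$. Every $f\in X$ can be written, modulo polynomials, as*
$$f=Y+T^*Z,\qquad\|Y\|_\infty+\|Y\|_X+\|Z\|_X\lesssim\|f\|_X.$$

Taking $m(\xi)$ to be contraction with $\xi/|\xi|$ gives $dY=df$. This solves the Bourgain–Brezis problem for Hodge systems in all these spaces and all degrees $1\le l\le N-1$, removing the restrictions listed above. Taking $m$ scalar shows that $f$ can be made bounded by changing $\hat f$ only inside an arbitrarily narrow open cone.

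Now let $\mathcal W\subset\mathcal S'(\mathbb R^N;\mathbb C^\ell)$ be a closed subspace invariant under translations and dilations. Examples are $\ker L$ and
$$\mathcal W_T=\{G:P_kTG=0\text{ for all }k\}.$$
Call a Radon measure $G$ *admissible* if $\int(1+|x|)^{-N-1}d|G|<\infty$. Put
$$\kappa=\inf\{\dim_HE:\ |G|(E)>0\text{ for some admissible }G\in\mathcal W\},$$
with $\kappa=N$ if there is no such $G$. For a positive measure $\nu$, let $[\nu]_\gamma=\sup_Q\nu(Q)/\ell_Q^\gamma$, where $Q$ runs over dyadic cubes and $\ell_Q$ is the side length.

**Theorem 3.** *Let $F\in\mathcal W$ be a finite measure.*

*(a) If $0<\beta<\kappa$, then $F=\sum_i\lambda_iA_i$ with $\beta$-atoms $A_i$ and $\sum_i|\lambda_i|\lesssim\|F\|$.*

*(b) If $N-\alpha<\kappa$, then $\int|I_\alpha F|\,d\nu\lesssim[\nu]_{N-\alpha}\|F\|$.*

*(c) If $1\le t<N/\alpha$ and $N-\alpha t<\kappa$, then $\int|I_\alpha F|\,g\lesssim[g^t]_{N-\alpha t}^{1/t}\|F\|$ for all $g\ge0$.*

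*If $\mathcal W=\mathcal W_T$ and $m$ has constant rank, the threshold is sharp: each assertion fails when its condition "$<\kappa$" is replaced by "$>\kappa$".*

In (b), $I_\alpha F=\Gamma(\alpha/2)^{-1}\int_0^\infty\tau^{\alpha/2-1}e^{\tau\Delta}F\,d\tau$, and the integral converges absolutely $\nu$-almost everywhere. Part (c) strengthens the $L^{q,1}$ estimate, since $[g^t]_{N-\alpha t}^{1/t}\lesssim\|g\|_{L^{N/\alpha,\infty}}$.

Part (a) is a converse to the dimension theorem of [SS]. Thus any qualitative dimension bound, such as those of [ADHR], yields uniform inequalities. For example, closed $l$-forms have $\kappa=N-l$, so (b) holds for $\alpha>l$ and fails for $\alpha<l$.

I do not compute $\kappa$ in general or treat equality at the threshold, where (b) can fail [RSS]. The constants come from compactness and are not explicit.

**Credit for the method.** Mass increments across scales, and compactness where those increments are small, come from [ASW, St1]. I also use Pliss's counting lemma [P] and the standard principal-cube construction. The main new steps are Lemma 6, which turns Hausdorff dimension into uniform exponential decay, and Proposition 7, which tolerates errors in the constraint.

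## 2. Local masses

Let $D_k$ be the dyadic cubes of side $2^{-k}$, let $D_n(R)$ be the $n$th generation of descendants of $R$, and let $Q_0=[0,1)^N$. Put
$$w_Q(x)=(1+\operatorname{dist}(x,Q)/\ell_Q)^{-N-1},\qquad w=w_{Q_0}.$$
We have $w_Q(x)\approx w_Q(y)$ when $|x-y|\lesssim\ell_Q$. For some $C_0=C_0(N)\ge1$,
$$w_Q\le w_R\ \ (Q\subset R),\qquad\sum_{Q\in D_k}w_Q\le C_0,\qquad\sum_{Q\in D_n(R)}w_Q\le C_0w_R.\tag{4}$$
If $\mathcal E\subset D_n(Q_0)$, then $\mathcal E$ has at most $2^{nN}$ elements, so
$$\sum_{Q\in\mathcal E}w_Q(x)\le C_\varepsilon2^{-n}w(x)\qquad\text{when }\operatorname{dist}\big(x,\textstyle\bigcup\mathcal E\big)\ge\varepsilon.\tag{5}$$

For kernels denoted by Greek letters, write $\varphi_k=2^{kN}\varphi(2^k\cdot)$. Fix a smooth even probability density $\sigma$ supported in $B(0,1/2)$. Then $\rho=\sigma_0*\sigma_1*\cdots$ is a smooth probability density supported in $\overline B(0,1)$, and $\rho_k=\sigma_k*\rho_{k+1}$. Define
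$$F_k=\rho_k*F,\qquad e_k=\sigma_k*|F_{k+1}|-|F_k|\ge0.$$
By telescoping, $\sum_k\int e_k\le\|F\|$. With $\sigma_{k,n}=\sigma_k*\cdots*\sigma_{n-1}$ and $\sigma_{k,k}=\delta_0$, we also have
$$\sigma_{k,n}*|F_n|=|F_k|+\sum_{i=k}^{n-1}\sigma_{k,i}*e_i.\tag{6}$$

For $Q\in D_k$ and $n\ge0$, set
$$a_Q=\sum_{j\ge0}2^{-j}\int w_Q|F_{k+j}|,\qquad d_Q^{(n)}=\sum_{j\ge0}\min(1,2^{n-j})\int w_Qe_{k+j},\qquad d_Q=d_Q^{(0)}.$$
We may assume $F\neq0$, so that every $a_Q$ is positive. Clearly
$$a_Q\le2\|F\|,\qquad d_Q^{(n)}\le2^nd_Q,\qquad\sum_Qd_Q^{(n)}\lesssim(n+1)\|F\|.\tag{7}$$

**Lemma 4.** *For $Q\in D_k$, $n\ge0$ and $\varphi\in\mathcal S$,*
$$\sum_{P\in D_n(Q)}a_P\lesssim\sum_{j\ge0}2^{-j}\int w_Q|F_{k+n+j}|\lesssim a_Q+d_Q^{(n)},\tag{8}$$
$$\sup_Q|\varphi_k*F|\le C_\varphi2^{kN}a_Q.\tag{9}$$
*The constants in (8) do not depend on $n$, and $C_\varphi$ is a fixed Schwartz seminorm.*

*Proof.* Integrating (6) against $w_Q$ gives
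$$\int w_Q|F_{k+n+j}|\lesssim a_Q+\sum_{0\le i<n+j}\int w_Qe_{k+i}.$$
Multiply by $2^{-j}$ and sum. Together with (4), this proves (8).

For (9), write $F=F_k+\sum_{i\ge k}(F_{i+1}-\sigma_i*F_{i+1})$ and use
$$|\varphi_k-\varphi_k*\sigma_i|(x)\le C_\varphi2^{k-i}2^{kN}(1+2^k|x|)^{-N-1},\qquad i\ge k.\tag{10}$$
∎

In particular, at every point,
$$\sum_k2^{-k\alpha}|P_kF|+\int_0^\infty\tau^{\alpha/2-1}|e^{\tau\Delta}F|\,d\tau\lesssim\mathcal A_\alpha F:=\sum_Q\ell_Q^{\alpha-N}a_Q1_Q.\tag{11}$$

## 3. Measures without cancellation

Let $\mathcal C$ consist of the measures $\mu=|G|$, where $G\in\mathcal W$ is admissible and
$$|\rho_k*G|=\rho_k*|G|\qquad\text{for all }k\ge0.$$
Write $\mu[Q]=\int w_Q\,d\mu$. This class has two useful properties.

*Invariance.* If $\ell_R\le1$, then $\mathcal C$ is preserved by push-forward under the translation and dilation taking $R$ to $Q_0$.

*Compactness.* Suppose $\mu^i=|G^i|\in\mathcal C$ and $\mu^i[Q_0]\le1$. Along a subsequence, $\mu^i\to\mu$ vaguely, and $G^i\to G$ both vaguely and in $\mathcal S'$. Then $G\in\mathcal W$, $|G|\le\mu$, and $\rho_k*\mu=|\rho_k*G|\le\rho_k*|G|$ for $k\ge0$. Hence $\mu=|G|\in\mathcal C$.

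Define $\kappa_*$ in the same way as $\kappa$, but using only measures in $\mathcal C$. Thus $\kappa\le\kappa_*\le N$.

**Lemma 5.** *If $\mathcal W$ contains no $v\delta_0$ with $v\ne0$, then $\kappa_*>0$.*

*Proof.* An admissible $G\in\mathcal W$ has no point masses, because its blow-ups at $x$ converge in $\mathcal S'$ to $G(\{x\})\delta_0$.

We claim that, for some $n$, we have $\mu[Q]\le\frac12\mu[Q_0]$ for all $\mu\in\mathcal C$ and $Q\in D_n(Q_0)$. Otherwise there are $\mu^n\in\mathcal C$ and $Q_n\in D_n(Q_0)$ with $\mu^n[Q_0]=1$ and $\mu^n[Q_n]>\frac12$. Along a subsequence, $Q_n$ tends to a point $x$ and $\mu^n\to\mu\in\mathcal C$. By (5), $\mu(\{x\})\ge\frac12$, a contradiction.

Iterating the claim gives $\mu(Q)\le2\ell_Q^{1/n}\mu[R]$ for $Q\subset R\in D_0$. Hence $\kappa_*\ge1/n$. ∎

From now on, $p$ denotes an auxiliary exponent close to $1$, and $p'=p/(p-1)$.

**Lemma 6.** *Let $0<\beta<\kappa_*$. There are $n_0$ and $C$ such that*
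$$\Big(\sum_{Q\in D_n(Q_0)}\mu[Q]^p\Big)^{1/p}\le C2^{-n\beta/p'}\mu[Q_0]$$
*whenever $\mu\in\mathcal C$, $n\in n_0\mathbb N$ and $1<p\le1+1/(n_0N)$.*

*Proof.* Fix $\gamma\in(\beta,\kappa_*)$. Say that $Q\subset R$ is *persistent in $R$* if
$$\mu[P]\ge(\ell_P/\ell_R)^\gamma\mu[R]\qquad\text{for every dyadic }P\text{ with }Q\subseteq P\subseteq R.$$

*Step 1: persistent cubes carry little mass.* We show that for every $\eta>0$ there is $n_0$ such that
$$\sum_{\substack{Q\in D_{n_0}(R)\\Q\text{ persistent in }R}}\mu[Q]\le\eta\,\mu[R]\qquad(\mu\in\mathcal C,\ \ell_R\le1).\tag{12}$$
By invariance, take $R=Q_0$. Suppose that for each $n$ some $\mu^n$ with $\mu^n[Q_0]=1$ violates (12) in generation $n$.

By (4), each $\mu^n$ has at most $C_02^{j\gamma}$ persistent cubes in generation $j$. Pass to a diagonal subsequence along which, for each $j$, this family is eventually constant, and $\mu^n\to\mu\in\mathcal C$. Let $E_j$ be the closure of the union of the limiting family. The compact sets $E_j$ decrease, and $E=\bigcap_jE_j$ has dimension at most $\gamma$.

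For large $n$, the persistent cubes of generation $n$ lie in $E_j$. So (4) and (5) give
$$\eta\le C_0\,\mu^n\big(E_j+\overline B(0,\varepsilon)\big)+C_\varepsilon2^{-n}.$$
Let $n\to\infty$, then $\varepsilon\to0$, then $j\to\infty$. We obtain $\mu(E)\ge\eta/C_0$, which contradicts $\gamma<\kappa_*$.

*Step 2: a heavy cube has many persistent stretches.* Put $c=1-\beta/\gamma$. Choose $\eta$ with $(C_0\eta)^c=1/4$, and take $n_0$ from Step 1. Normalize $\mu[Q_0]=1$ and let $n=Jn_0$. Call $Q\in D_n(Q_0)$ *heavy* if $\mu[Q]>2^{-n\beta}$.

For a heavy cube with ancestors $Q_0\supset Q_1\supset\dots\supset Q_n=Q$, put
$$x_j=\log_2\mu[Q_j]+\gamma j,\qquad y_j=\min_{j\le i\le n}x_i.$$
Then $x_{j+1}-x_j\le\gamma$, and $y_j$ is nondecreasing with $y_n-y_0\ge(\gamma-\beta)n$. If $y_{j+1}>y_j$, then $y_j=x_j$ and $y_{j+1}-y_j\le\gamma$. Therefore $x_j=y_j$ for at least $cn$ indices $j<n$.

At least $cJ-1$ of these indices lie in $[0,n-n_0]$ and in a single residue class modulo $n_0$. Call the set of such indices $\mathcal J$. For each $j\in\mathcal J$, the cube $Q_{j+n_0}$ is persistent in $Q_j$.

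*Step 3: summation.* There are at most $n_02^J$ possible sets $\mathcal J$. Fix one, and sum $\mu[Q]$ over all $Q$ having these persistence properties, working from the finest generation upwards. Each stretch $[j,j+n_0]$ with $j\in\mathcal J$ contributes a factor $\eta$, by (12). Each of the at most $|\mathcal J|+1$ gaps contributes a factor $C_0$, whatever its length, by (4). Consequently
$$\sum_{Q\text{ heavy}}\mu[Q]\le n_02^JC_0(C_0\eta)^{cJ-1}\le C2^{-n/n_0}.$$
Since $\mu[Q]\le1$, it follows that
$$\sum_Q\mu[Q]^p\le C_02^{-n\beta(p-1)}+C2^{-n/n_0}.$$
As $\beta(p-1)\le1/n_0$, the lemma follows. ∎

## 4. The main estimate

We treat two settings together.

- **Exact setting:** $F\in\mathcal W$, and $b_Q=0$.
- **Inexact setting:** $\mathcal W=\mathcal W_T$, the measure $F$ is arbitrary, and
$$b_Q=\sum_{j\in\mathbb Z}2^{-(N+1)|j|}\int w_Q|P_{k+j}TF|\qquad(Q\in D_k).$$

**Proposition 7.** *Let $0<\beta<\kappa_*$. For every $p>1$ sufficiently close to $1$, there are $n\geq1$ and $\varepsilon>0$, independent of $F$ and $R$, such that*
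$$d_R+b_R\le\varepsilon a_R\quad\Longrightarrow\quad\|a\|_{\ell^p(D_n(R))}\le2^{-n\beta/p'}a_R.$$

*Proof.* By scaling, take $R=Q_0$. Fix $\beta_1\in(\beta,\kappa_*)$, and take $n_0$ and $p$ as in Lemma 6 for $\beta_1$. Note that $p'>N$.

Consider any sequence $F^i$ with $a_{Q_0}=1$ and $d_{Q_0}+b_{Q_0}\to0$. By (9), it is equicontinuous on $\mathcal S$. Along a subsequence, $F^i\to G$ in $\mathcal S'$, and $F^i_j\to G_j=\rho_j*G$ locally uniformly for each $j$. We have $G\in\mathcal W$: this follows from closedness in the exact setting, and from Fatou's lemma in the inexact setting.

By (7) and (8), $\int w|G_j|\le C$ for all $j\ge0$. Thus $G$ is a measure with $\int w\,d|G|\le C$. Since $d_{Q_0}\to0$, identity (6) gives
$$|G_k|=\sigma_{k,j}*|G_j|\qquad(0\le k<j).$$
As $j\to\infty$, we have $|G_j|\to|G|$ vaguely and $\sigma_{k,j}\to\rho_k$ uniformly, with supports in a fixed ball. Hence $|G_k|=\rho_k*|G|$. So $\mu=|G|$ belongs to $\mathcal C$, and $\mu[Q_0]\le C$.

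Fix $n\in n_0\mathbb N$. For $Q\in D_n(Q_0)$, split
$$a_Q(F^i)=\sum_{j\ge0}2^{-j}\int w_Q|F^i_{n+j}|$$
into three parts.

1. The terms with $j\ge n$. By (4) and (8), their sum over $Q$ is $\lesssim2^{-n}(1+d_{Q_0}^{(2n)})$.
2. The terms with $j<n$, integrated over $\{\operatorname{dist}(x,Q_0)>1\}$. By (5) and (8), their sum over $Q$ is $\lesssim2^{-n}(1+d_{Q_0}^{(n)})$.
3. The remainder, a finite sum of integrals over a compact set. Its limit is at most $\sum_j2^{-j}\int w_Q\,(\rho_{n+j}*\mu)\lesssim\mu[Q]$.

Lemma 6 now gives, along the subsequence,
$$\limsup_i\|a(F^i)\|_{\ell^p(D_n(Q_0))}\le C\big(2^{-n}+2^{-n\beta_1/p'}\big),$$
where $C$ depends neither on $n$ nor on the sequence. Choose $n$ so that the right side is less than $2^{-n\beta/p'}$. If no $\varepsilon$ worked for this $n$, a sequence of counterexamples with $\varepsilon\to0$ would contradict the last display. ∎

Put
$$\mathcal B=\{R:b_R>\varepsilon a_R/2\},\qquad c_R=d_R+a_R1_{\mathcal B}(R).$$
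Then $c_R\lesssim d_R+b_R$. In the exact setting, $c_R=d_R$.

**Corollary 8.** *There are numbers $\omega(R,Q)\ge0$, depending on $F$, such that*
$$a_Q\lesssim\sum_{R\supseteq Q}c_R\,\omega(R,Q),\qquad\|\omega(R,\cdot)\|_{\ell^p(D_j(R))}\le2^{-j\beta/p'}.\tag{13}$$

*Proof.* Let $\theta=2^{-n\beta/p'}$. If the hypothesis of Proposition 7 fails at $R$, then $a_R\lesssim c_R$, and we can use (7) and (8). So for every $R$,
$$\|a\|_{\ell^p(D_n(R))}\le\theta(a_R+Cc_R).$$
For $Q\in D_n(R)$, put $y_Q=\theta a_Q/\|a\|_{\ell^p(D_n(R))}$. Then
$$a_Q\le y_Q(a_R+Cc_R),\qquad\|y\|_{\ell^p(D_n(R))}=\theta.$$
Iterate this towards larger cubes. After $i$ steps the remainder is at most $2\theta^i\|F\|$, which tends to $0$.

If $Q\in D_{in}(R)$ with $i\ge1$, let $\omega(R,Q)$ be the product of the $i$ factors $y$ met between $Q$ and $R$. Otherwise let $\omega(R,Q)=0$. Both assertions follow. ∎

## 5. Proof of Theorem 1 and Corollary 2

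Use the inexact setting. Cocancellation and Lemma 5 give $\kappa_*>0$. Fix $\beta\in(0,\kappa_*)$ and $p<q$ for which (13) holds.

**Proof of (2).** Consider the map sending $(x_R)_{R\in D_{k-j}}$ to $(\omega(R,Q)x_R)_{Q\in D_k}$, where $R$ is the ancestor of $Q$. It has norm at most $2^{-j\beta/p'}$ on both $\ell^p$ and $\ell^\infty$. By interpolation and (13),
$$\|a\|_{\ell^{q,r}(D_k)}\lesssim\sum_{j\ge0}2^{-j\beta/p'}\big(\|d\|_{\ell^1(D_{k-j})}+\|b\|_{\ell^{q,r}(D_{k-j})}\big).$$
By (9), the left side controls $2^{-k\alpha}\|P_kF\|_{L^{q,r}}$.

The map $f\mapsto(\int w_Qf)_{Q\in D_k}$ has norm $O(1)$ from $L^1$ to $\ell^1$, and norm $O(2^{-kN})$ from $L^\infty$ to $\ell^\infty$. Hence
$$\|b\|_{\ell^{q,r}(D_k)}\lesssim\sum_{j\in\mathbb Z}2^{-|j|}\,2^{-(k+j)\alpha}\|P_{k+j}TF\|_{L^{q,r}}.$$
Young's inequality in $\ell^s$ and (7) give (2). For $\alpha=N$, use $\ell^\infty$ throughout.

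**Proof of (1) and (3).** Let $h=\sup_k2^{-k\alpha}|P_kTF|$, and note that $h\lesssim M(TI_\alpha F)$. By (11) and duality, it suffices to prove
$$\int g\,\mathcal A_\alpha F\lesssim\|F\|+\|h\|_{L^{q,r}}\qquad\text{for }g\ge0,\ \|g\|_{L^{q',r'}}\le1.$$

Choose $t\in(1,q')$ so close to $q'=N/\alpha$ that $N/t-\alpha<\beta/p'$. Put
$$g_Q=\Big(\frac1{|Q|}\int_Qg^t\Big)^{1/t},\qquad z_Q=\ell_Q^\alpha g_Q.$$
Then $z_Q\lesssim1$. Since $t<p'$,
$$\|z\|_{\ell^{p'}(D_j(R))}\le\|z\|_{\ell^t(D_j(R))}=2^{j(N/t-\alpha)}z_R.$$
By (13), Hölder's inequality and (7),
$$\int g\,\mathcal A_\alpha F\le\sum_Qa_Qz_Q\lesssim\sum_Rc_Rz_R\lesssim\|F\|+\sum_{R\in\mathcal B}a_Rz_R.$$

It remains to bound the last sum over an arbitrary finite family $\mathcal B'\subset\mathcal B$. Select the maximal cubes of $\mathcal B'$. Inside each selected cube $S$, select the maximal $R\in\mathcal B'$ with $g_R>2g_S$, and continue in this way.

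Let $E_S$ be $S$ with all smaller selected cubes removed. These sets are disjoint, and $|E_S|\ge|S|/2$. Every $R\in\mathcal B'$ satisfies $g_R\le2g_S$ for the smallest selected $S\supseteq R$. Therefore (8), (7) and $S\in\mathcal B$ give
$$\sum_{R\in\mathcal B'}a_Rz_R\lesssim\sum_Sz_S\sum_{j\ge0}2^{-j\alpha}\big(a_S+d_S^{(j)}\big)\lesssim\sum_Sz_Sb_S+\|F\|.$$
Finally, $b_S\lesssim\ell_S^{-\alpha}\int w_Sh\lesssim\ell_S^{N-\alpha}\inf_SMh$. Thus
$$\sum_Sz_Sb_S\lesssim\sum_S\int_{E_S}(M(g^t))^{1/t}\,Mh\lesssim\|h\|_{L^{q,r}},$$
by Hölder's inequality and the maximal theorem in Lorentz spaces. ∎

**Proof of Corollary 2.** Let $X'$ be the space with opposite smoothness and conjugate exponents. Let $\mathcal S_0$ be the Schwartz functions with all moments zero. By (1) or (2),
$$|\langle F,f\rangle|\lesssim\|f\|_X\big(\|F\|_{L^1}+\|TF\|_{X'}\big)\qquad(F\in\mathcal S_0).$$
Extend the functional $(F,TF)\mapsto\langle F,f\rangle$ to $L^1\times(\mathcal S_0,\|\cdot\|_{X'})$ by Hahn–Banach. The dual of the second factor is $X$. We obtain $Y\in L^\infty$ and $Z\in X$, with the required bounds, such that $f=Y+T^*Z$. Since $T^*$ is bounded on $X$, the bound for $\|Y\|_X$ follows. ∎

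## 6. Proof of Theorem 3(a)–(c)

Use the exact setting, so that $\sum_Rc_R=\sum_Rd_R\lesssim\|F\|$.

### Parts (b) and (c)

For (b), put $t=1$ and $z_Q=\ell_Q^{\alpha-N}\nu(Q)$. For (c), put $z_Q=\ell_Q^\alpha g_Q$ as above. After normalization, in both cases
$$z_Q\le1,\qquad\sum_{Q\in D_j(R)}z_Q^t\le2^{j(N-\alpha t)}.$$
Choose $\beta\in(N-\alpha t,\kappa)$, and choose $p$ in (13) with $p'\ge t$. Then $\|z\|_{\ell^{p'}(D_j(R))}\le2^{j(N-\alpha t)/p'}$, so
$$\sum_Qa_Qz_Q\lesssim\sum_Rd_R\sum_{j\ge0}2^{-j(\beta-N+\alpha t)/p'}\lesssim\|F\|.$$
Now apply (11).

### Part (a)

*Step 1: a summable majorant.* Take $\beta<\beta_1<\beta_2<\kappa$, and use (13) with $\beta_2$. For $Q\in D_j(R)$,
$$\omega(R,Q)\le2^{-j\beta_1}+2^{j\beta_1(p-1)}\omega(R,Q)^p.$$
The second term has uniformly bounded sum over all $Q\subseteq R$. Hence
$$a_Q\le C\sup_{R\supseteq Q}d_R(\ell_Q/\ell_R)^\beta+d'_Q,\qquad d'_Q\geq0,\qquad\sum_Qd'_Q\lesssim\|F\|.$$
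Put $\lambda_R=2Cd_R+2d'_R$ and $\Lambda_R=\lambda_R\ell_R^{-\beta}$. Then
$$\sum_R\lambda_R\lesssim\|F\|,\qquad0<a_Q\le\ell_Q^\beta\sup_{R\supseteq Q}\Lambda_R.$$
Since $\Lambda_R\to0$ along the ancestors of $Q$, there is a largest cube $\pi Q\supseteq Q$ attaining this supremum. Let $\mathcal F$ be the family of all cubes $\pi Q$. For $S\in\mathcal F$ we have $\pi S=S$, and so $a_S\le\lambda_S$.

*Step 2: a partition of unity.* Order $\mathcal F$ totally, in such a way that $\Lambda_{S'}>\Lambda_S$ implies $S'\succ S$. Choose cutoffs $1_S\le\chi^S\le1_{2S}$ with Lipschitz constant $O(1/\ell_S)$. Define
$$f_k^S=\chi^S1_{\{2^{-k}\le\ell_S\}},\qquad u_k^S=f_k^S\prod_{S'\succ S}(1-f_k^{S'}).$$
For fixed $k$, the positive numbers $\Lambda_S$ with $\ell_S\ge2^{-k}$ are summable. The corresponding cubes can therefore be listed in decreasing order. We need three facts.

First, $\sum_Su_k^S=1$, because $f_k^{\pi Q}=1$ on each $Q\in D_k$.

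Second,
$$\ell_Q\ge2^{-k}\ \text{ and }\ u_k^S\not\equiv0\text{ on }Q\quad\Longrightarrow\quad a_Q\le\Lambda_S\ell_Q^\beta.\tag{14}$$
Indeed, $f_k^{\pi Q}=1$ on $Q$, so $\pi Q\succ S$ is impossible.

Third,
$$\sum_S|u_k^S(x)-u_{k+1}^S(y)|\le2\sum_S|f_k^S(x)-f_{k+1}^S(y)|.\tag{15}$$
Indeed, on any finite initial segment of the list, each partial derivative of the map $(f^S)\mapsto(u^S)$ has $\ell^1$ norm at most $2$ when all $f^S\in[0,1]$.

*Step 3: the decomposition.* Set
$$v_k^S=u_k^SF_k,\qquad A_S=\sum_k\big(v_{k+1}^S-\sigma_k*v_{k+1}^S\big).$$
The double series in $S$ and $k$ converges absolutely when tested against $\varphi\in\mathcal S$, because
$$\sum_k\int|F_{k+1}|\,|\varphi-\sigma_k*\varphi|\le C_\varphi\|F\|\sum_k\min(2^{-k},2^{kN}).$$
Thus $\sum_SA_S=\sum_k(F_{k+1}-F_k)=F$. Only terms with $2^{-k-1}\le\ell_S$ occur in $A_S$. So $A_S$ is supported in $\overline{4S}$ and has mean zero.

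*Step 4: total variation.* The partial sum of $A_S$ over $k<n$ equals
$$v_n^S+\sum_{k<n}\big(v_k^S-\sigma_k*v_{k+1}^S\big).$$
Since $F_k=\sigma_k*F_{k+1}$,
$$\big(v_k^S-\sigma_k*v_{k+1}^S\big)(x)=\int\sigma_k(x-y)\big(u_k^S(x)-u_{k+1}^S(y)\big)F_{k+1}(y)\,dy.$$
Let $S\in D_i$ and $|x-y|\le2^{-k-1}$. Then $|f_k^S(x)-f_{k+1}^S(y)|$ vanishes if $k+1<i$, and is $\lesssim2^{i-k}w_S(y)$ otherwise. Also $\sum_S\|v_n^S\|_1\le\|F\|$. By (15), lower semicontinuity and Fatou's lemma, the $A_S$ are measures and
$$\sum_S\|A_S\|\lesssim\|F\|+\sum_{S\in\mathcal F}a_S\lesssim\|F\|.$$

*Step 5: the heat bound.* Let $2^{-i}\le\sqrt\tau<2^{1-i}$. By (9) and (14),
$$\|v_k^S\|_\infty\lesssim2^{k(N-\beta)}\Lambda_S.$$
Since $\beta<N$, the terms with $k<i$ contribute $O(2^{i(N-\beta)}\Lambda_S)$ to $e^{\tau\Delta}A_S(x)$. By (10), the remaining terms contribute at most
$$C2^{iN}\sum_{Q\in D_i}w_Q(x)\sum_{k\ge i}2^{i-k}\int_Q|v_{k+1}^S|.$$
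The inner sum is at most $2a_Q$. If it is nonzero, then $a_Q\le2^{-i\beta}\Lambda_S$ by (14). Therefore
$$\tau^{(N-\beta)/2}\|e^{\tau\Delta}A_S\|_\infty\lesssim\lambda_S\ell_S^{-\beta}.$$
So $A_S$ is $C(\lambda_S+\|A_S\|)$ times a $\beta$-atom, and these coefficients have sum $O(\|F\|)$. ∎

## 7. Sharpness

Let $\mathcal W=\mathcal W_T$, where $m$ has constant rank, and let $\kappa<\gamma<N$. Choose an admissible $G\in\mathcal W$ and a compact set $E$ with $\dim_HE<\gamma$ and $|G|(E)>0$.

*Localization.* Let $\Pi(\xi)$ be the orthogonal projection onto $(\ker m(\xi))^\perp$. By constant rank, $\Pi=m^+m$ with a smooth pseudoinverse $m^+$. Take $\hat\zeta\in C_c^\infty$ equal to $1$ near $0$, and let $K$ be the kernel with symbol $(1-\hat\zeta)\Pi$. Then $K*G=0$. The kernel $K$ is a multiple of $\delta_0$ plus a principal value kernel bounded by $C|x|^{-N}(1+|x|)^{-2}$.

Take $\chi\in C_c^\infty$ equal to $1$ on $E$. Then
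$$K*(\chi G)(x)=\int K(x-y)(\chi(y)-\chi(x))\,dG(y).$$
This belongs to $L^1$, since $\int|K(x-y)||\chi(y)-\chi(x)|\,dx\lesssim w(y)$. Hence
$$F=\chi G-\zeta*(\chi G)-K*(\chi G)$$
is a finite measure with $|F|(E)>0$. It lies in $\mathcal W$, because $\hat F=(1-\hat\zeta)(I-\Pi)\widehat{\chi G}$.

By the dimension theorem of [SS] quoted in Section 1, $F$ is not an $\ell^1$-sum of $\beta$-atoms for any $\beta\ge\gamma$. So (a) is sharp.

*Failure of (b) and (c).* Now let $\gamma=N-\alpha t>\kappa$. We construct $g\geq0$ with $[g^t]_\gamma<\infty$ and $\int g|I_\alpha F|=\infty$. The case $t=1$ also disproves (b).

Fix a radially nonincreasing $\psi\in C_c^\infty$ equal to $1$ on $B(0,\sqrt N)$. Apply the differentiation theorem to $dF/d|F|$. After shrinking $E$, keeping $|F|(E)>0$, we may assume that
$$|\psi_k*F(x)|\ge\tfrac12\,\psi_k*|F|(x)\qquad(x\in E,\ k\ge k_0).\tag{16}$$

Let $\mu$ be the restriction of $|F|$ to $E$. Let $\mathcal T_i$ be the family of maximal dyadic cubes with $\mu(S)>2^{Ni}\ell_S^\gamma$. Each $\mathcal T_i$ covers $\mu$-almost every point, since $\mathcal H^\gamma(E)=0$.

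If $Q$ contains a cube of $\mathcal T_i$, maximality gives $\mu(Q)\le2^{Ni+\gamma}\ell_Q^\gamma$. In particular, the families $\mathcal T_i$ are disjoint. Put $\mathcal T=\bigcup_{i\ge i_0}\mathcal T_i$, with $i_0$ so large that all these cubes have side at most $2^{-k_0}$. Then
$$\sum_{S\in\mathcal T}\mu(S)=\infty,\qquad\sum_{S\in\mathcal T,\,S\subseteq Q}\ell_S^\gamma\le\sum_{i:\ \mu(Q)\le2^{Ni+\gamma}\ell_Q^\gamma}2^{-Ni}\mu(Q)\lesssim\ell_Q^\gamma.\tag{17}$$

Set
$$W_S=(1+\operatorname{dist}(\cdot,S)/\ell_S)^{-N-\alpha},\qquad g=\sum_{S\in\mathcal T}\ell_S^{-\alpha}W_S.$$
We have $\psi_k*F=((-\Delta)^{\alpha/2}\psi_k)*I_\alpha F$ and $|(-\Delta)^{\alpha/2}\psi(x)|\lesssim(1+|x|)^{-N-\alpha}$. Applying (16) at a point of $E\cap S$ gives
$$\mu(S)\lesssim\ell_S^{-\alpha}\int W_S|I_\alpha F|.$$
Hence $\int g|I_\alpha F|=\infty$.

It remains to bound $[g^t]_\gamma$. For numbers $0\le x_k\le C$, we have $(\sum_k2^{k\alpha}x_k)^t\lesssim\sum_k2^{k\alpha t}x_k$. To see this, split the left sum at an index where $2^{k\alpha t}$ is comparable to the right side. Thus
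$$g^t\lesssim\sum_{S\in\mathcal T}\ell_S^{\gamma-N}W_S.$$
Integrate over a dyadic cube $Q$. The cubes larger than $Q$ contribute $O(\ell_Q^\gamma)$, by a geometric series. If $S\subseteq Q'$ and $\ell_{Q'}=\ell_Q$, then
$$\ell_S^{-N}\int_QW_S\lesssim(1+\operatorname{dist}(Q,Q')/\ell_Q)^{-N-\alpha}.$$
Sum over $S\subseteq Q'$ using (17), and then over $Q'$. This gives $\int_Qg^t\lesssim\ell_Q^\gamma$ and completes the proof of Theorem 3. ∎

## References

[A1] D. Arsénio, *The trace-free Beurling–Ahlfors transform and the Bourgain–Brezis problem for Hodge systems*, arXiv:2608.04237.

[A2] D. Arsénio, *Bourgain–Brezis selection maps for Hodge systems in Besov and Triebel–Lizorkin spaces*, arXiv:2609.33876.

[ADHR] A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, *Dimensional estimates and rectifiability for measures satisfying linear PDE constraints*, Geom. Funct. Anal. 29 (2019).

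[ASW] R. Ayoush, D. Stolyarov, M. Wojciechowski, *Sobolev martingales*, Rev. Mat. Iberoam. 37 (2021).

[BB] J. Bourgain, H. Brezis, *New estimates for elliptic equations and Hodge type systems*, J. Eur. Math. Soc. 9 (2007).

[BRWY] P. Bousquet, E. Russ, Y. Wang, P.-L. Yung, *Approximation in higher-order Sobolev spaces and Hodge systems*, J. Funct. Anal. 276 (2019).

[C] E. Curcă, *Bourgain–Brezis spaces obtained by real interpolation*, arXiv:2604.23158.

[D] X. Dai, W. Deng, Y. Shi, T. Wu, Y. Yang, *Bounded representatives in critical Sobolev–Hodge spaces*, arXiv:2608.07845.

[HS] F. Hernandez, D. Spector, *Fractional integration and optimal estimates for elliptic systems*, Calc. Var. Partial Differential Equations 63 (2024).

[P] V. A. Pliss, *On a conjecture of Smale*, Differ. Uravn. 8 (1972).

[RSS] B. Raiţă, D. Spector, D. Stolyarov, *A trace inequality for solenoidal charges*, Potential Anal. 59 (2023).

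[Sp] D. Spector, *An optimal Sobolev embedding for $L^1$*, J. Funct. Anal. 279 (2020).

[SS] D. Spector, D. Stolyarov, *On dimension stable spaces of measures*, arXiv:2405.10728.

[SSS] D. Spector, C. Stockdale, D. Stolyarov, *An atomic decomposition for functions of bounded variation*, 2025.

[SSV] A. Schikorra, D. Spector, J. Van Schaftingen, *An $L^1$-type estimate for Riesz potentials*, Rev. Mat. Iberoam. 33 (2017).

[St1] D. Stolyarov, *Hardy–Littlewood–Sobolev inequality for $p=1$*, Sb. Math. 213 (2022); arXiv:2010.05297.

[St2] D. Stolyarov, *Anisotropic Bourgain–Brezis inequalities*, arXiv:2608.21135.

[VS] J. Van Schaftingen, *Limiting Sobolev inequalities for vector fields and canceling linear differential operators*, J. Eur. Math. Soc. 15 (2013).
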